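\documentclass[a4paper]{amsart}
\usepackage{a4wide,amsmath,amsthm,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\setenumerate{label=\rm{(\roman*)}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
\newtheorem{conjecture}[proposition]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\def\RR{\mathbb{R}}
\def\bs{\mathbf{s}}
\def\be{\mathbf{e}}
\def\bz{\mathbf{0}}
\def\cE{\mathcal{E}}
\def\eps{\varepsilon}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Span}{span}

\title{Local structure and scribability of polytopes with many facets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A polytope of even dimension $d=2k$ with $n$ vertices has $O(n^k)$ facets. We prove that, locally, there is only one way to attain this order: all but $o(n^k)$ facets of any such polytope are simplices lying deep inside a join of $k$ long paths, as in a cyclic polytope. In particular, only $o(n^k)$ facets fail to be simplices, which confirms a conjecture of Erickson for $4$-polytopes. We then turn to scribability. Polytopes with all $j$-faces tangent to a sphere can have $\Omega(n^k)$ facets exactly when $j\in\{0,d-2,d-1\}$, and for $j=d-2$ the maximum is $(1+o(1))(n/k)^k$. For circumscribed polytopes, each of the paths lies in a $3$-dimensional flat.
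\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1957 Motzkin announced that no polytope has more faces than the cyclic polytope of the same dimension and number of vertices. McMullen proved this Upper Bound Theorem in 1970~\cite{McM}. In dimension $2k$, with $n$ vertices, it allows $(1+o(1))n^k/k!$ facets. Motzkin also thought that the extremal polytope was unique, which is far from true. The extremal polytopes are the neighborly ones. They come in superexponential numbers~\cite{She,Pad}, and their realization spaces can be arbitrarily complicated~\cite{AP}. Still less is known about polytopes that merely have the extremal \emph{order} of facets.

This lack of structure is an obstacle in the scribability problems of Steiner~\cite{Stei} and Schulte~\cite{Sch}. A polytope is \emph{$j$-scribable} if it has a realization with all $j$-faces tangent to a sphere. Gonska and Ziegler asked how such a condition restricts face numbers~\cite{GZ}. Cyclic polytopes are inscribable, so the Upper Bound Theorem is sharp for $j=0$. Chen and Padrol proved that large cyclic polytopes of dimension $d\ge4$ are not $j$-scribable for any other $j$~\cite{CP}. For $j>d/2$ their proof depends on the special structure of these polytopes, and they conjectured that no large neighborly polytope is circumscribable. Doolittle, Labb\'e, Lange, Sinn, Spreer and Ziegler used Miquel's theorem to exclude cyclic polytopes with at least $d+4$ vertices, and neighborly $4$-polytopes with $8$ vertices~\cite{DLL}.

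We give a structure theorem that applies to all polytopes of even dimension, and deduce upper bound theorems for scribed polytopes from it. Throughout, $d=2k\ge4$ is fixed and $n\to\infty$.

\subsection{Polytopes with many facets}

A \emph{$t$-grid} in a $d$-polytope consists of $k$ \emph{paths} $x^i_{-t},\dots,x^i_{t+1}$, $1\le i\le k$, formed by distinct vertices, such that
\[
F_\bs=\{x^1_{s_1},x^1_{s_1+1},\dots,x^k_{s_k},x^k_{s_k+1}\}
\]
is the vertex set of a facet for every $\bs\in\{-t,\dots,t\}^k$. Its \emph{center} is the simplex $F_\bz$. In the polar polytope, a grid is a patch of a product of $k$ polygons. By Gale's evenness condition, almost every facet of a cyclic polytope is the center of a large grid. Our main result is that nothing else can happen.

\begin{theorem}\label{thm:grid}
For all $t\ge1$ and $\eps>0$ there is an $n_0$ such that, in every $d$-polytope with $n\ge n_0$ vertices, all but at most $\eps n^k$ proper faces are faces of centers of $t$-grids.
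\end{theorem}

Thus every neighborly polytope of even dimension is locally cyclic almost everywhere. The theorem has the following numerical consequences.

\begin{theorem}\label{thm:erickson}
A $d$-polytope with $n$ vertices has only $o(n^k)$ faces that are not simplices, and only $o(n^k)$ faces of dimension $d-3$ that do not lie in exactly four facets. Moreover, $f_j=\binom{k}{d-1-j}f_{d-1}+o(n^k)$ for all $0\le j\le d-1$.
\end{theorem}

Erickson conjectured that no $4$-polytopes or $3$-spheres have $\Omega(n^2)$ non-simplicial facets; see~\cite{Eri,NSW}. Nevo, Santos and Wilson refuted this for spheres~\cite{NSW}. For polytopes they constructed examples with $\Omega(n^{3/2})$ non-simplicial facets, or with as many edges of degree three, and to our knowledge no upper bound of order below $n^2$ was known. Theorem~\ref{thm:erickson} proves the conjecture for polytopes, in every even dimension. By lifting, $n$ points in $\RR^3$ have only $o(n^2)$ non-simplicial Delaunay cells. Convexity is essential because of~\cite{NSW}. So is the parity of the dimension, since Erickson found $(2k+1)$-polytopes with $\Omega(n^k)$ non-simplicial facets~\cite{Eri}.

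The heart of the proof is Proposition~\ref{prop:web}, an analogue for faces of polytopes of the $(6,3)$-theorem of Ruzsa and Szemer\'edi~\cite{RS}. For $d=4$ it says that a family of edge-disjoint triangular faces has size $o(n^2)$, a question close to Kalai's on almost disjoint triangles in space~\cite{KS}. We use the regularity lemma in the way that Ruzsa and Szemer\'edi do.

\subsection{$j$-scribability}

Let $\varphi_j(n)$ be the largest number of facets of a $j$-scribable $d$-polytope with $n$ vertices, or $0$ if there is none. We know that $\varphi_0(n)=(1+o(1))n^k/k!$.

\begin{theorem}\label{thm:scribed}
We have $\varphi_j(n)=o(n^k)$ for $1\le j\le d-3$, while
\[
\varphi_{d-2}(n)=(1+o(1))(n/k)^k\qquad\text{and}\qquad\varphi_{d-1}(n)\ge(1-o(1))(n/k)^k .
\]
\end{theorem}

By polarity, the middle statement is an asymptotically sharp Upper Bound Theorem for edge-scribed polytopes with $n$ facets. We do not determine the constant for circumscribed polytopes, but we show that having many facets forces them into very special position. Tangency of the facet hyperplanes, that is, weak circumscribability in the sense of~\cite{CP}, is enough for this.

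\begin{theorem}\label{thm:flat}
In a weakly circumscribed $d$-polytope, every path of every grid lies in a $3$-dimensional flat. For any $1\le j\le d-1$, a $j$-scribable $d$-polytope whose graph is complete has $o(n^k)$ facets.
\end{theorem}

As a by-product, the theorem of Chen and Padrol on cyclic polytopes holds for all neighborly polytopes of even dimension. This includes the even-dimensional case of their conjecture.

\medskip

Section~\ref{sec:tools} fixes notation and collects tools. Section~\ref{sec:forbidden} exhibits a finite configuration that no polytope contains, and Section~\ref{sec:webs} uses it to prove the $(6,3)$-theorem. Theorem~\ref{thm:grid} is proved for simplicial polytopes in Section~\ref{sec:simplicial} and in general in Section~\ref{sec:general}. Section~\ref{sec:scribed} deals with scribability, and Section~\ref{sec:open} lists what remains open.

\section{Dual view of polytopes}\label{sec:tools}

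Until the end of Section~\ref{sec:simplicial} we work with the polar of a simplicial polytope, a simple $d$-polytope $P\subset\RR^d$ with $n$ facets. After a perturbation, any $d$ facet hyperplanes meet in exactly one point and no $d+1$ meet. We identify a facet with an affine function that vanishes on it and is nonnegative on $P$. We identify a face with the set of facets containing it, and write $\tau+c$ and $\tau-c$ for adding and removing a facet. The set of facets at a vertex $v$ is $\sigma(v)$.

\subsection{Counting faces}

We use the Upper Bound Theorem in two forms; see~\cite[Chapter 8]{Zie}. A polytope of dimension at most $e$ with $m$ facets has $O(m^{\lfloor e/2\rfloor})$ faces. If the edges of $P$ are oriented by a generic linear function, the number $h_i$ of vertices with $i$ upward edges is $O(n^{k-1})$ unless $i=k$.

A facet \emph{crosses} a set if its hyperplane meets that set.

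\begin{lemma}\label{lem:cells}
For $1\le m\le n$, the polytope $P$ is covered by $O((n/m)^k)$ closed $d$-simplices, called \emph{cells}, such that for each cell $\Delta$:
\begin{enumerate}
\item $O(m)$ facets cross $\Delta$;
\item $O(m^k)$ faces meet $\Delta$, and $O(m^{k-1})$ of them lie in any given facet;
\item $O(m^{k-1})$ faces meet $\partial\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Matou\v sek's Shallow Cutting Lemma~\cite{Mat}, at level $0$, covers $P$ by $O((n/m)^k)$ simplices whose interiors are crossed by at most $m$ facets each. Any other hyperplane meeting $\Delta$ passes through a vertex of $\Delta$, so there are at most $d(d+1)$ of them. This gives (i). Let $\Phi$ be $\Delta$, its intersection with a facet of $P$, or a facet of $\Delta$. A face of $P$ meeting $\Phi$ contains a vertex of $P\cap\Phi$, and each point lies in at most $2^d$ faces. Now apply the Upper Bound Theorem to $P\cap\Phi$.
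\end{proof}

\begin{lemma}\label{lem:caps}
Let $X$ be a finite multiset of points of $P$, and let $\eta>0$. There is a set $Z$ of affine functions, called \emph{caps}, none of which vanishes at a point of $X$, such that:
\begin{enumerate}
\item each cap is negative at no more than $\eta|X|$ points of $X$;
\item for each facet $a$, with some exceptions, there is a set $Z(a)$ of at most $d+1$ caps such that at every point of $X$ on $a$ one of them is negative.
\end{enumerate}
The numbers of caps and of exceptions are bounded in terms of $k$ and $\eta$.
\end{lemma}

\begin{proof}
By the $\eps$-net theorem~\cite{HW}, there is a set $R\subset X$ of bounded size that meets every open half-space containing more than $\eta|X|$ points of $X$. Add to $R$ the vertices of a $d$-simplex in the interior of $P$. The affine functions that are nonnegative on $R$ form a pointed cone. Let $Z$ generate its extreme rays, so that (i) holds. If $a$ contains no point of $R$, then $a-\delta$ is in the cone for a small $\delta>0$. It is therefore a nonnegative combination of $d+1$ members of $Z$, which gives (ii). Finally, add a tiny positive constant to each cap.
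\end{proof}

\subsection{Combinatorial tools}

Digraphs have no loops. A digraph is \emph{$2$-colorable} if its vertices can be split into two sets, neither of which contains a directed cycle. Besides Ramsey's theorem, we use the following results.

\begin{description}
\item[Regularity \cite{Sze}] For $\delta>0$ there is a $K$ with the following property. Both sides of any bipartite graph on $n+n$ vertices can be split into at most $K$ parts of nearly equal size so that all but a $\delta$-fraction of the pairs of parts are $\delta$-regular. This means that any two subsets of relative size at least $\delta$ span a density within $\delta$ of that of the pair.
\item[Testing \cite{AT}] Hereditary properties of digraphs are testable with one-sided error. In particular, for $\theta>0$ there are $h$ and $\theta_1>0$ with the following property. If a digraph on $m\ge h$ vertices cannot be made $2$-colorable by deleting fewer than $\theta m^2$ arcs, then at least $\theta_1m^h$ ordered $h$-tuples of distinct vertices induce digraphs that are not $2$-colorable.
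\item[Boxes \cite{Erd}] Let $E\subset\Omega^h$ have density $\theta$, and choose $N$ elements of $\Omega$ for each coordinate, independently and uniformly. All $N^h$ transversals lie in $E$ with probability at least $\theta^{N^h}$, by repeated use of Jensen's inequality.
\item[Shadows \cite{LW}] If $\mathcal K$ is a family of $j$-sets with $s$ distinct $(j-1)$-subsets in total, then $|\mathcal K|\le s\,|\mathcal K|^{1/j}$.
\item[Cliques \cite{Zyk}] A graph on $m$ vertices with no $K_{k+1}$ has at most $(m/k)^k$ copies of $K_k$.
\end{description}

\section{A forbidden configuration}\label{sec:forbidden}

\begin{definition}
Let $H$ be a digraph. An \emph{$H$-configuration of size $(N,N')$} in $P$ consists of:
\begin{itemize}
\item sets of facets $Y_1,\dots,Y_{k-2},B$, each of size $N'$;
\item for each vertex $\alpha$ of $H$, sets of facets $A_\alpha=\{a_{\alpha,s}\}$ and $C_\alpha=\{c_{\alpha,s}\}$ and affine functions $z_{\alpha,s}$, where $1\le s\le N$;
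\item for each arc $\alpha\to\beta$, a $d$-simplex $\Delta_{\alpha\beta}$.
\end{itemize}
All these facets must be distinct. For every $Y\in Y_1\times\dots\times Y_{k-2}$ we require:
\begin{enumerate}[label=(C\arabic*)]
\item for $b\in B$ and $e\in\{a_{\alpha,s},c_{\alpha,s}\}$, the face $Y+b+e$ contains a point where $z_{\alpha,s}<0$ and $z_{\alpha,s'}>0$ for all $s'\ne s$;
\item for each arc $\alpha\to\beta$ and all $a\in A_\alpha$, $c\in C_\beta$, the face $Y+a+c$ meets $\Delta_{\alpha\beta}$;
\item for each arc $\alpha\to\beta$, the members of $B$, $C_\alpha$ and $A_\beta$ are positive on $\Delta_{\alpha\beta}$.
\end{enumerate}
\end{definition}

Informally, $A_\alpha$ and $C_\alpha$ are interleaved along the faces $Y+b$, and yet $A_\alpha$ meets $C_\beta$ far away from $C_\alpha$ and $A_\beta$.

\begin{proposition}\label{prop:forbidden}
For every $h$ there are $N$ and $N'$ such that $P$ contains no $H$-configuration of size $(N,N')$ in which $H$ has $h$ vertices and is not $2$-colorable.
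\end{proposition}

The idea is to trade a large set of facets for two of its members, at the price of two dimensions.

\begin{lemma}\label{lem:zero}
Let $U$ be a polytope, and let $X$ be a set of affine functions with more members than $U$ has vertices. Suppose that each $x\in X$ vanishes at a point $p_x\in U$ where all members of $X$ are nonnegative. Then two members of $X$ have a common zero in $U$.
\end{lemma}

\begin{proof}
Each member is nonpositive at some vertex, so two of them, $x$ and $x'$, are nonpositive at the same vertex $w$. The map $(x,x')$ sends $p_x$, $p_{x'}$ and $w$ to the two nonnegative half-axes and the nonpositive quadrant of $\RR^2$. The convex hull of three such points contains the origin.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forbidden}]
Call a \emph{system} a polytope $U$ together with a list of sets of affine functions, such that any choice of one function from each set has a common zero in $U$ at which all functions in these sets are nonnegative. By (C2), each arc gives a system
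\[
(\Delta_{\alpha\beta};\,Y_1,\dots,Y_{k-2},A_\alpha,C_\beta).
\]
For $e\in\{a_{\alpha,s},c_{\alpha,s}\}$, let $U_e$ be the part of a simplex containing $P$ where
\[
e=0,\qquad z_{\alpha,s}\le-\delta,\qquad z_{\alpha,s'}\ge\delta\ \ (s'\ne s),\qquad e'\ge\delta\ \ (e'\in A_\alpha\cup C_\alpha,\ e'\neq e).
\]
The points in (C1) may be taken in the relative interiors of their faces. Hence $(U_e;Y_1,\dots,Y_{k-2},B)$ is a system for small $\delta>0$.

\emph{Eliminating a set.} Let $X$ be one of the sets. For every system involving $X$, and every choice of functions from its other sets, let $U'$ be the part of $U$ where the chosen functions vanish and all functions in these other sets are nonnegative. The number of polytopes $U'$, and their numbers of vertices, are bounded independently of $|X|$. Color each pair in $X$ by the list of those $U'$ in which it has a common zero. If $X$ is large enough, it has a large monochromatic subset, and by Lemma~\ref{lem:zero} the color of this subset is the full list. So $X$ has three members, any two $x,x'$ of which \emph{eliminate} $X$: each system involving $X$ remains a system when $X$ is dropped and $U$ is replaced by $U\cap\{x=x'=0\}$.

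We eliminate $Y_1,\dots,Y_{k-2},B$ in this order. Then, for one $\alpha$ after another, we eliminate $A_\alpha$ and $C_\alpha$ together, by coloring pairs of indices $s$; no system involves both sets. Beforehand we shrink the sets so that each is large compared with those eliminated later. This determines $N$ and $N'$. The pairs chosen in $Y_1,\dots,Y_{k-2}$ vanish on a $4$-flat $M$. The pair $b,b'$ chosen in $B$ cuts out a plane $L\subset M$, which meets every $U_e$.

\emph{Choosing the indices.} When we reach $\alpha$, we are offered three indices, and hence six functions $e$. Pick $p_e\in U_e\cap L$. At $p_e$ the function $e$ vanishes and the other five are positive. So the six functions define the edges of a convex hexagon in the projective closure of $L$, with $p_e$ inside the edge $e$. The half-plane $z_{\alpha,s}<0$ contains just two of these six points, so the edges $a_{\alpha,s}$ and $c_{\alpha,s}$ are consecutive. Two of these three pairs of edges run in the same direction around the hexagon. Call them $a_\alpha,c_\alpha$ and $a'_\alpha,c'_\alpha$, and use their indices for the elimination. The edges $a_\alpha,c_\alpha,a'_\alpha,c'_\alpha$ appear in this cyclic order. Since the diagonals of the polar quadrilateral cross, some function
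\[
\ell_\alpha=\lambda a_\alpha+\lambda'a'_\alpha-\mu c_\alpha-\mu'c'_\alpha,\qquad\lambda,\lambda',\mu,\mu'>0,
\]
vanishes on $L$. On $M$ it is therefore a linear combination of $b$ and $b'$. So $\ell_\alpha/(b+b')$ is an affine function $g_\alpha(\xi)$ of the single variable $\xi=b'/(b+b')$.

\emph{The contradiction.} In the end, each arc $\alpha\to\beta$ gives a point of $M\cap\Delta_{\alpha\beta}$ where $a_\alpha,a'_\alpha,c_\beta,c'_\beta$ vanish. By (C3), at this point $b+b'>0$ and $\ell_\alpha<0<\ell_\beta$. Hence $g_\alpha(\xi)<0<g_\beta(\xi)$ for some $\xi$. Color $\alpha$ according to whether $g_\alpha$ has positive slope, and take a monochromatic directed cycle. On this cycle every $g_\alpha$ takes both signs, so it has a unique root. The roots strictly decrease along the cycle if the slopes are positive, and strictly increase if they are negative. Both are impossible.
\end{proof}

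\section{Webs}\label{sec:webs}

A \emph{web} in $P$ is a set of tuples $\rho=(Y,b,a,c)$ of $k+1$ distinct facets with a common point, where $Y$ is a $(k-2)$-tuple, such that two members with the same $Y$ agree in at most one of their last three entries.

\begin{proposition}\label{prop:web}
Every web has $o(n^k)$ members.
\end{proposition}

\begin{proof}
Suppose that a web has at least $\eps n^k$ members, with $n$ large. Constants may depend on $k$ and $\eps$. We will find a configuration forbidden by Proposition~\ref{prop:forbidden}.

For each member $\rho$, write $a_\rho,c_\rho$ for its last two entries and fix a point $p_\rho$ of its face. Call $T=(Y,b)$ its \emph{tube}. The pairs $(a,c)$ on one tube form a matching, so the web has at most $n^k$ members. Let $\Gamma_Y$ be the bipartite graph of all pairs $(a,c)$ that occur with $Y$. Each edge of $\Gamma_Y$ comes from exactly one member.

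\emph{Step 1: Regularity.} Put $\delta=\eps/100$, and take a $\delta$-regular partition of each $\Gamma_Y$, with at most $K$ parts on each side. Call a member \emph{regular} if $(a,c)$ lies in a $\delta$-regular pair of density at least $2\delta$. At most $4\delta n^k$ members are not regular. Put $\theta=\delta^3/(8K^2)$.

\emph{Step 2: Cells.} By Lemma~\ref{lem:cells}, cover $P$ by a constant number of cells, each crossed by at most $\eps\theta n/30$ facets. To the edge of $\Gamma_Y$ that comes from $\rho$, assign a cell containing $p_\rho$. Call an ordered pair of members $(Y,b,a,c)$, $(Y,b,a',c')$ \emph{obstructed} if $(a,c')$ is an edge of $\Gamma_Y$ whose cell is crossed by $b$, $c$ or $a'$. Given $Y$, $a$ and $c'$, each of $b,c,a'$ determines the other two. So there are at most $\eps\theta n^{k+1}/10$ obstructed pairs, and at most $\eps n^{k-1}/10$ tubes carry more than $\theta n^2$ of them.

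\emph{Step 3: Caps.} Take $h$ and $\theta_1$ from the testing theorem, and $N,N'$ from Proposition~\ref{prop:forbidden}. A \emph{pattern} is a digraph on $\{1,\dots,h\}$ that is not $2$-colorable, with a cell attached to each arc. Let $\theta_2$ be $\theta_1$ divided by the number of patterns, and put $\theta_3=\theta_2^{N^h}$.

Apply Lemma~\ref{lem:caps} to the points $p_\rho$. Ignore the $O(n^{k-1})$ members for which $a_\rho$ is exceptional. For the others, choose $z_\rho\in Z(a_\rho)$ with $z_\rho(p_\rho)<0$. Call an ordered pair $(\rho,\rho')$ on the same tube \emph{close} if $z_\rho(p_{\rho'})<0$. Such a pair is determined by $a_\rho$ and $\rho'$, so there are at most $(d+1)\eta n^{k+1}$ close pairs. Choose $\eta$ so small that at most $\eps n^{k-1}/10$ tubes carry more than $\theta_3\eps^2n^2/(8hN^2)$ of them.

\emph{Step 4: Types.} The \emph{type} of $\rho$ records the indices of the parts containing $a_\rho$ and $c_\rho$, the cells crossed by $a_\rho$, the cells crossed by $c_\rho$, the cap $z_\rho$, and the signs of all caps at $p_\rho$. The number $\kappa$ of types is a constant. Discard the members that are not regular, and then those whose type occurs fewer than $\delta n/\kappa$ times on their tube. At least $0.9\,\eps n^k$ members remain, so at least $0.4\,\eps n^{k-1}$ tubes keep $\eps n/2$ members or more. At least $0.2\,\eps n^{k-1}$ of these tubes were not singled out in Steps 2 and 3.

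Fix such a tube $T=(Y,b)$, with $m$ members. A \emph{shuffle} permutes the entries $c_\rho$ among the members of each type on $T$. Fix a shuffle, and let $c^*_\rho$ be the entry that $\rho$ receives. Define a digraph $D$ on the members of $T$ as follows: there is an arc $\rho\to\rho'$ if $(a_\rho,c^*_{\rho'})$ is an edge of $\Gamma_Y$ whose cell is crossed by none of $b$, $c^*_\rho$, $a_{\rho'}$. If only the last condition fails, then $\rho$ and the original owner of $c^*_{\rho'}$ form an obstructed pair, because shuffles respect types. So this happens for at most $\theta n^2$ pairs.

\emph{Step 5: $D$ is far from $2$-colorable.} Suppose that $D$ becomes $2$-colorable after deleting some arcs. Order the larger color class, which has at least $\eps n/4$ members, so that all remaining arcs inside it point backwards. For each part $A$ on the first side of $\Gamma_Y$, mark the first $\lceil\delta|A|\rceil$ members of this class with $a_\rho\in A$. For each part $C$ on the second side, mark the last $\lceil\delta|C|\rceil$ members with $c^*_\rho\in C$. If there are fewer, mark them all.

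At most $2\delta n+2K$ members are marked, so some $\rho$ is unmarked. Let $a_\rho\in A$ and $c^*_\rho\in C$. The pair $(A,C)$ is $\delta$-regular of density at least $2\delta$. The members marked for $A$ precede $\rho$, and those marked for $C$ follow it. Between them, $\Gamma_Y$ has at least $\delta^3|A||C|\ge2\theta n^2$ edges. At least $\theta n^2$ of these give arcs of $D$. They point forwards, so they have all been deleted.

\emph{Step 6: The configuration.} By the testing theorem, at least $\theta_2m^h$ tuples of members of $T$ induce one and the same pattern. By the box inequality, there are at least $\theta_3m^{hN}$ arrays $(\rho_{\alpha,s})_{\alpha\le h,\,s\le N}$ all of whose transversals induce it. By Step 3, at least half of these arrays have no close pair $(\rho_{\alpha,s},\rho_{\alpha,s'})$ with $s\ne s'$. For such an array, its $hN$ members are distinct. Put
\[
a_{\alpha,s}=a_\rho,\qquad c_{\alpha,s}=c^*_\rho,\qquad z_{\alpha,s}=z_\rho,\qquad\text{where }\rho=\rho_{\alpha,s}.
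\]
These choices satisfy (C1)--(C3) for the single tube $T$. For (C1), note that the face $T+c^*_\rho$ contains a point at which all caps have the same signs as at $p_\rho$.

Call a pattern together with such facets and caps a \emph{datum}. Every shuffle produces $\Omega(n^{hN})$ data that are valid for $T$. Since each type on $T$ has $\Omega(n)$ members, a uniformly random shuffle produces a given datum with probability $O(n^{-hN})$. So $\Omega(n^{2hN})$ data are valid for $T$, and this remains true after we discard those with a repeated facet. There are only $O(n^{2hN})$ data in all. Hence one of them is valid for $\Omega(n^{k-1})$ tubes. By the box inequality, these tubes include a product $Y_1\times\dots\times Y_{k-2}\times B$ of sets of size $N'$. This gives the forbidden configuration.
\end{proof}

\section{Simplicial polytopes}\label{sec:simplicial}

The goal of this section is the following case of Theorem~\ref{thm:grid}.

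\begin{proposition}\label{prop:simplicial}
For fixed $t$, all but $o(n^k)$ facets of a simplicial $d$-polytope with $n$ vertices are centers of $t$-grids.
\end{proposition}

We keep working with the polar $P$, whose edges we orient by a generic linear function. Fix a small $\eps>0$. In this section, \emph{few} means $O(\eps n^k)$, with a constant depending only on $k$.

Put $\ell_1=\lceil1/\eps\rceil$ and $m_i=\lceil(\ell_i/\eps)^{2k}\rceil$. Let $\ell_{i+1}>\ell_i$ be the bound from Lemma~\ref{lem:cells} on the number of vertices in a cell, for the parameter $m_i$. Each vertex lies in at most $2^d$ faces. So for some $i\le1/\eps$, few vertices lie on a $k$-face whose number of vertices is in $(\ell_i,\ell_{i+1}]$. Put $\ell=\ell_i$ and $m=m_i$, and use the cells for this $m$.

Call a $k$-face a \emph{base} if it has at most $\ell$ vertices, and \emph{large} if it has more than $\ell_{i+1}$. A large face that meets a cell meets its boundary. Hence \emph{only $O(m^{k-1})$ large faces meet any one cell}.

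\subsection{Pairing the facets at a vertex}

\begin{lemma}\label{lem:good}
All but few vertices $v$ are \emph{good}, in the following sense.
\begin{enumerate}
\item The upward edges at $v$ span a base, and so do the downward edges.
\item Every $(k+1)$-subset of $\sigma(v)$ that contains a base contains exactly two.
\item If $T+a$ and $T+c$ are distinct bases in $\sigma(v)$, then no base in $\sigma(v)$ contains both $a$ and $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that every $k$-face at $v$ is a base or large.

(i) All but $O(n^{k-1})$ vertices have $k$ upward edges. They span a $k$-face whose lowest vertex is $v$, and only $O(n^k/\ell)$ faces have more than $\ell$ vertices. The downward case is the same.

(ii) A set of $k+1$ facets that contains three bases can be written as $(Y,b,a,c)$, so that the bases omit $b$, $a$ and $c$. A base has at most $k\ell$ facets. So a greedy choice finds a web containing a fraction $1/(3k\ell)$ of all such faces. By Proposition~\ref{prop:web} there are $o(n^k)$ of them, and each has at most $\ell$ vertices.

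To exclude a single base, fix a cell $\Delta$ and a facet $c$. Let $\mathcal K_c$ be the family of bases $\tau\not\ni c$ such that the face $\tau+c$ meets $\Delta$ and $\tau-a+c$ is large for all $a\in\tau$. Let $s_c$ count the large faces in $c$ that meet $\Delta$. Then $\sum_cs_c=O(m^{k-1})$, and $|\mathcal K_c|=O(m^{k-1})$ by Lemma~\ref{lem:cells}. The shadow inequality gives
\[
\sum_c|\mathcal K_c|\le\sum_cs_c\,|\mathcal K_c|^{1/k}=O(m^{k-1/k}).
\]
Summing over the cells, these faces have $O(\ell m^{-1/k}n^k)$ vertices in total, which is few.

(iii) By (ii) we may assume that $T-b+a+c$ is large for all $b\in T$. Fix a cell $\Delta$. Let $\mathcal K_{ac}$ be the family of all $T$ with this property for which $T+a$ is a base and the face $T+a+c$ meets $\Delta$. Call $(a,c)$ \emph{heavy} if $|\mathcal K_{ac}|>m^{k-3/2}$.

Let $s_{ac}$ count the large faces in $a\cap c$ that meet $\Delta$. Over the pairs that are not heavy,
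\[
\sum|\mathcal K_{ac}|\le\sum s_{ac}\,m^{(k-3/2)/(k-1)}=O(m^{k-1/(2k-2)}).
\]
Only $O(m^k)$ faces meet $\Delta$, so there are $O(m^{3/2})$ heavy pairs. Thus $O(m^{k-1/2})$ bases meeting $\Delta$ contain a heavy pair. A vertex in $\Delta$ that violates (iii) lies on a face counted in one of these two estimates, and each such face has at most $\ell$ vertices. Summing over the cells again gives few vertices.
\end{proof}

\begin{lemma}\label{lem:pairs}
At a good vertex $v$, the set $\sigma(v)$ splits into $k$ pairs of \emph{mates} whose $2^k$ transversals are exactly the bases at $v$. Of the two edges that leave two mates, exactly one is upward. If an edge joins two good vertices and replaces the facet $x$ by $x^*$, then $x^*$ takes the place of $x$ in the pairing.
\end{lemma}

\begin{proof}
Fix a base $\tau\subset\sigma(v)$. By (ii), each $c\in\sigma(v)\setminus\tau$ has a unique $a\in\tau$ for which $\tau-a+c$ is a base. Put $c$ in the class of $a$. By (iii), no base contains two members of one class, so every base is a transversal of the $k$ classes. By (i), $\sigma(v)$ is the union of two bases. Hence each class is a pair, and it has exactly one upward edge. By (ii), exchanging any member of a base for its mate gives a base, so all transversals are bases.

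For the last statement, consider the bases contained in $\sigma(v)-x$. The mate of $x$ is their only common element. Two of the remaining facets are mates if and only if none of these bases contains both. The same description holds at the other end of the edge.
\end{proof}

\subsection{From pairs to grids}

Call a $2$-face \emph{mixed} if it lies on a base. At a good vertex, the mixed $2$-faces are the $4\binom k2$ faces spanned by two edges that leave facets from different pairs.

\begin{lemma}\label{lem:quad}
All but few vertices are good and lie on no mixed $2$-faces other than quadrilaterals.
\end{lemma}

\begin{proof}
Call a mixed $2$-face \emph{clean} if all its vertices are good. Since few vertices are not good, few mixed $2$-faces are not clean. Among the facets containing a clean face $G$, exactly two have their mates outside this set. By Lemma~\ref{lem:pairs}, they are the same two at all vertices of $G$, and the edges of $G$ lie alternately on mates of the one and of the other. So $G$ has an even number of vertices, at least four.

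For a mixed $2$-face $G$, let $\mu_G$ be its number of good vertices. Let $\nu_G=1$ if its lowest vertex is good, and $\nu_G=0$ otherwise. A good vertex lies on $4\binom k2$ mixed faces and is the lowest vertex of $\binom k2$ of them. Thus $\sum_G(\mu_G-4\nu_G)=0$, and therefore
\[
\sum_{G\text{ clean}}(\mu_G-4)+\sum_{G\text{ not clean}}\mu_G=O(\eps n^k).
\]
A clean face that is not a quadrilateral has $\mu_G\le3(\mu_G-4)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:simplicial}]
The graph of $P$ has degree $d$. So for all but $O_t(\eps n^k)$ vertices $v$, every vertex within distance $k(t+1)$ of $v$ is as in Lemma~\ref{lem:quad}. Let $\{x^i_0,x^i_1\}$ be the pairs at such a vertex $v$.

The two edges that leave $x^i_0$ and $x^i_1$ span a polygon. By Lemma~\ref{lem:pairs}, within $t+1$ steps of $v$, consecutive edges of this polygon lie on mates. So none of these vertices is its lowest one, and the polygon has more than $2t+2$ edges. Label the facets along it by $x^i_{-t},\dots,x^i_{t+1}$.

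We show by induction on $\|\bs\|_1$ that there is a vertex $v_\bs$ with pairs $\{x^i_{s_i},x^i_{s_i+1}\}$. This is clear if $\bs$ has at most one nonzero coordinate. Otherwise, move two coordinates one step towards $0$ to obtain $\bs'$. The edges from $v_{\bs'}$ to the two intermediate vertices span a mixed $2$-face. It is a quadrilateral, and its fourth vertex is $v_\bs$.

Facets from different paths are distinct, because they occur together at some $v_\bs$. So we have found a $t$-grid in the polar of $P$. As $\eps$ was arbitrary, the proof is complete.
\end{proof}

\section{Non-simplicial polytopes}\label{sec:general}

We return to the primal picture. Let $Q$ be any $d$-polytope with $n$ vertices. An order $\prec$ on the vertices defines the \emph{pulling triangulation} of each face $F$: the first vertex of $F$ is joined to the triangulations of those facets of $F$ that do not contain it. Together these form the boundary of a simplicial polytope $Q_\prec$; see~\cite{DRS}. We say \emph{simplex} for a facet of $Q_\prec$.

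\begin{lemma}\label{lem:colors}
Suppose that the vertices of a polytope $F$ are colored so that every maximal simplex of every pulling triangulation has exactly two vertices of each color. Then $F$ is a simplex.
\end{lemma}

\begin{proof}
Otherwise, let $G$ be a minimal face that is not a simplex, of dimension $j\ge2$. Choose a maximal chain of faces $F=F_0\supset\dots\supset F_r=G$, and vertices $x_i\in F_i\setminus F_{i+1}$. Let $\Phi$ be a facet of $G$, and let $x$ be a vertex of $G$ outside $\Phi$. An order that starts with $x_0,\dots,x_{r-1},x$ produces the simplex $\{x_0,\dots,x_{r-1},x\}\cup\Phi$. So all vertices of $G$ outside $\Phi$ have the same color.

Two adjacent facets of $G$ cover only $j+1$ vertices, so they miss a common vertex. Hence this color does not depend on $\Phi$, and $G$ is monochromatic. But then $\Phi+x$ has at least three vertices of one color.
\end{proof}

\begin{proposition}\label{prop:pull}
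For some order $\prec$, all but $o(n^k)$ simplices are facets of $Q$.
\end{proposition}

\begin{proof}
Call a $k$-set of vertices \emph{thin} if it lies in exactly $2^k$ simplices. The transversals of the center of a grid are thin, since their links are boundaries of cross-polytopes. Fix a large $\ell$, and let $\prec$ be uniformly random.

First consider the facets $F$ of $Q$ with more than $\ell$ vertices. A simplex in $F$ contains the first vertex of $F$. If the simplex is the center of a grid, this vertex lies in one of its thin subsets $\tau$. A thin set lies in at most $2^k$ facets of $Q$. There are $O(n^k)$ pairs $\tau\subset F$ in which $\tau$ is a $k$-set lying in at most $2^k$ facets of $Q$. For each such pair, $\tau$ contains the first vertex of $F$ with probability at most $k/\ell$. With Proposition~\ref{prop:simplicial}, the expected number of simplices in these facets is $O(n^k/\ell)+o(n^k)$.

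It remains to show that only $o(n^k)$ facets $F$ with at most $\ell$ vertices are not simplices. Fix an order $\prec_0$ and $t>2^\ell$. All but $o(n^k)$ of these facets contain the center of a $t$-grid of $Q_{\prec_0}$. Then all simplices of $F$ belong to this grid, as they are within $2^\ell$ adjacency steps of the center. Color each vertex of $F$ by its path, and call a $k$-subset of $F$ \emph{deficient} if it misses a color.

Say that a $k$-set is \emph{near} a facet of $Q_{\prec_0}$ if each of its vertices lies in a facet at most $2^\ell$ steps away. Each facet has $O_\ell(1)$ sets near it. A deficient set that misses color $i$ is near all $2t+1$ facets $F_{s\be_i}$ of its grid. So there are $O_\ell(n^k/t)$ deficient sets in total.

By Lemma~\ref{lem:colors}, with probability at least $1/\ell!$ the facet $F$ contains a simplex of $Q_\prec$ that does not have two vertices of each color. If that simplex is the center of a grid of $Q_\prec$, then it is the union of two thin sets, one of which is deficient. So for every $\prec$ there are only $o(n^k)+O_\ell(n^k/t)$ such simplices. The number of facets $F$ in question is at most $\ell!$ times this. Now let $t$, and then $\ell$, tend to infinity.
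\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grid}]
By Propositions~\ref{prop:simplicial} and~\ref{prop:pull}, and because each simplex has $d$ neighbors, all but $o(n^k)$ simplices of a suitable $Q_\prec$ are centers of $t$-grids made of facets of $Q$. Every proper face of $Q$ contains a face of $Q_\prec$ of the same dimension. If the latter lies in such a center, then the two faces coincide.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erickson}]
The first claim is immediate. A face of a center that misses one of the paths lies in at least $2t+1$ simplicial facets, so there are $O(n^k/t)$ such faces. Every other $(d-3)$-face of a center lies in exactly four facets. This proves the second claim. Finally, $Q$ and $Q_\prec$ share all but $o(n^k)$ of their faces, and
\[
f_j(Q_\prec)=\sum_i\binom{i}{d-1-j}h_i=\binom{k}{d-1-j}h_k+O(n^{k-1}).\qedhere
\]
\end{proof}

\section{Scribed polytopes}\label{sec:scribed}

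As in~\cite{CP}, we regard $Q$ as a pointed cone in Lorentzian space of dimension $d+1$, and its vertices as vectors. A face of positive dimension is \emph{weakly tangent} to the sphere if the scalar product is degenerate on its span. It is \emph{tangent} if, in addition, the kernel is spanned by a vector in its relative interior. The proper faces of a tangent face span positive definite subspaces. Given a grid, $v_\bs$ denotes a normal vector of $F_\bs$ with $\sprod{v_\bs}{x}\ge0$ for all vertices $x$.

\subsection{The case $j\le d-3$}

\begin{proposition}\label{prop:low}
There is a $t$, depending only on $d$, such that no $j$-scribable $d$-polytope with $1\le j\le d-3$ contains a $t$-grid.
\end{proposition}

\begin{proof}
Since $j-1\le2(k-2)$, we can choose a face with $j-1$ vertices from the central edges of the first $k-2$ paths. Its face figure is edge-scribable, because vertex figures of $i$-scribable polytopes are $(i-1)$-scribable~\cite[Section~3.4]{CP}. The two remaining paths give a $K_{2t+2,2t+2}$ in its graph. The graph of an edge-scribed polytope is realized by tangencies in a ball packing of one dimension less~\cite{CP}. The smallest of these $4t+4$ balls touches $2t+2$ others, so $2t+2$ is at most the kissing number in dimension $d-1$.
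\end{proof}

\subsection{Circumscribability}

The next argument extends the classical fact that a quadric through seven vertices of a cube passes through the eighth; see~\cite[Section~3.2]{BS}. That fact was first used for scribability in~\cite{CP}, and later in~\cite{DLL}.

\begin{proposition}\label{prop:facets}
If $Q$ is weakly circumscribed, then each path of a grid spans a linear subspace of dimension at most $4$.
\end{proposition}

\begin{proof}
The Lorentzian quadratic form $q$ vanishes at all $v_\bs$. View the vertices as linear forms, and put $M^i_s=\{x^i_s=x^i_{s+1}=0\}$. Let $W$ be an intersection of some of the spaces $M^l_0$ with $l\ne i$.

\begin{quote}
$(*)$ Suppose that a quadratic form vanishes on $W\cap M^i_s$, and at all $v_\bs\in W$ with $s_i=s+1$ and $|s_l|\le1$ for $l\ne i$. Then it vanishes on $W\cap M^i_{s+1}$.
\end{quote}

Indeed, on $W\cap M^i_{s+1}$ the form is divisible by $x^i_s$. This factor is positive at the given vectors $v_\bs$, and they span $W\cap M^i_{s+1}$. So the other factor is zero. The same holds with $s-1$ in place of $s+1$.

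Let $I_i$ be the span of $x^i_{-1}x^i_1$, $x^i_0x^i_1$ and $x^i_0x^i_2$. These forms vanish on $M^i_{-1}$, $M^i_0$ and $M^i_1$. Put $W_i=\bigcap_{l>i}M^l_0$. We claim that $q=q_1+\dots+q_i$ on $W_i$, for some $q_l\in I_l$. For $i=0$ this says that $q(v_\bz)=0$.

Given $q_1,\dots,q_{i-1}$, the form $f=q-\sum_{l<i}q_l$ vanishes on $W_i\cap M^i_0$. By $(*)$ it also vanishes on $W_i\cap M^i_{\pm1}$. On $W_i\cap\{x^i_0=0\}$ it is therefore a multiple of $x^i_{-1}x^i_1$, so $f=\lambda x^i_{-1}x^i_1+x^i_0\,g$ on $W_i$, with $g$ linear. Then $g$ vanishes on $W_i\cap M^i_1$, so it is a combination of $x^i_1$ and $x^i_2$ on $W_i$. This proves the claim.

Thus $q=q_1+\dots+q_k$. Each $q_i$ vanishes at all $v_\bs$ with $|s_l|\le1$ for $l\ne i$. By $(*)$, it vanishes on every $M^i_s$. It has rank at most $4$, being a form in four variables. It has rank at least $3$, because it agrees with $q$ on the $3$-space $\bigcap_{l\ne i}M^l_0$, which contains two independent null vectors and so is nondegenerate. For a form of rank $3$ or $4$, every isotropic subspace of codimension $2$ contains the kernel. So all $x^i_s$ vanish on $\ker q_i$, which has codimension at most $4$.
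\end{proof}

\subsection{Ridge-scribability}

Here the grids are more rigid. We write $\hat x$ for the unit vector in the direction of a vertex $x$, and \emph{plane} for a linear subspace of dimension $3$.

\begin{lemma}\label{lem:ridge}
For a grid in a ridge-scribed polytope, put $\cE_i=\Span(\hat x^i_1-\hat x^i_{-1},\,\hat x^i_2-\hat x^i_0)$. These spaces are $2$-dimensional, independent and mutually orthogonal. The $i$-th path spans the plane $\Pi_i=(\sum_{l\ne i}\cE_l)^\perp$.
\end{lemma}

\begin{proof}
Each $F_\bs$ contains two independent null vectors. So $v_\bs$ is spacelike, and we scale it to unit length. Normals of adjacent facets span a degenerate subspace, so their product is $\pm1$.

Let $b^-,b,b^+$ be consecutive on one path, and let $(a_s)$ be another path. Let $\phi$ consist of $b$ and one edge from each of the remaining $k-2$ paths. A bar denotes orthogonal projection to $\phi^\perp$, followed by scaling to unit length. The kernel of the ridge $\phi+a_s+b^\pm$ is spanned by a positive combination of $\bar a_s$ and $\bar b^\pm$, so $\sprod{\bar a_s}{\bar b^\pm}=-1$. Hence the nonzero vector $w=\bar b^+-\bar b^-$ is orthogonal to $\phi$ and to all $a_s$. It is spacelike, since $w^\perp$ contains two tangent ridges $\phi+a_s+a_{s+1}$.

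The reflection in $w$ swaps $\bar b^\pm$. So for every $s$ it swaps the normals $v^\pm$ of the facets $\phi+a_s+a_{s+1}+b^\pm$. Thus $v^+-v^-$ is a nonzero multiple of $w$, which forces $\sprod{v^+}{v^-}=-1$. This multiple has length $2$ and positive product with $b^-$, so it does not depend on $s$.

It follows that $u^i_s=v_\bs-v_{\bs-\be_i}$ depends only on $i$ and $s=s_i$. It is orthogonal to $x^i_s$ and to all other paths. Since $\sprod{u^i_s}{v_\bs}=2$ whenever $s_i=s$, it is also orthogonal to every $u^l_{s'}$ with $l\ne i$. The $2k$ vectors $u^i_0,u^i_1$ are independent, because $v_\bz$ and the normals of its $2k$ neighbors are. So all claims hold with $\Span(u^i_0,u^i_1)$ in place of $\cE_i$. Define $\Pi_i$ with these spaces for the moment.

It remains to see that $u^i_0$ is parallel to $\hat x^i_1-\hat x^i_{-1}$; the case of $u^i_1$ is symmetric. Drop the index $i$. Let $G$ be the set of central vertices of the other paths, and let $R$ be the reflection in $u_0$. It preserves $\Pi_i$, fixes $G$ and $x_0$, and swaps $v_\bz$ with $v_{-\be_i}$. So $Rx_{-1}$ lies in $\Pi_i\cap v_\bz^\perp=\Span(x_0,x_1)$, and it spans a degenerate subspace together with $G$. Only multiples of $x_0$ and $x_1$ do so, because the orthogonal complement of $G$ in the span of $F_\bz$ has just two null lines. Since $R$ fixes $x_0$, we get $R\hat x_{-1}=\pm\hat x_1$. Taking the product with $v_{-\be_i}$ shows that the sign is $+$.
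\end{proof}

\begin{proposition}\label{prop:ridge}
A ridge-scribed $d$-polytope with $n$ vertices has at most $(1+o(1))(n/k)^k$ facets.
\end{proposition}

\begin{proof}
Here \emph{grid} means $1$-grid, and each facet is the center of $O(1)$ grids. Call the central edge of the $i$-th path, together with $\Pi_i$, a \emph{piece}. A vertex lies in at most two edges of $Q$ within a given plane. So a piece determines its path, and hence $\cE_i$.

Two planes share at most two vertices of $Q$. Hence, if $S$ is a set of $O(L^{1.2})$ vertices, there are $O(L^{0.2})$ planes with at least $L$ vertices in $S$. By inclusion--exclusion, these planes carry at most $|S|+O(L^{0.4})$ pieces with both ends in $S$. Our task is to show that almost all grids use only such rich planes.

Let $P$ be the polar of some $Q_\prec$, in general position. The center of a grid is a vertex of $P$. The central edges of all paths but the $i$-th define a polygon $G$ of $P$. Call $(G,\Pi_i)$ a \emph{run} of the grid. The \emph{members} of a run are the centers of all grids that have this run. By Lemma~\ref{lem:ridge}, a run is determined by the other $k-1$ pieces. Call a grid \emph{$L$-long} if each of its runs has at least $L$ members within $L^{1.1}$ steps of the center along $G$.

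We claim that if $L$ is large and $m=L^{1.2}\le n$, then only $O(n^kL^{-0.1})$ grids are $L$-long but not $L^{1.1}$-long. Take the cells of Lemma~\ref{lem:cells}, and consider the $L$-long grids centered in one cell $\Delta$. The boundary of a polygon meets $\Delta$ in $O(1)$ arcs, each with $O(m)$ vertices. Only $O(m^{k-1})$ polygons meet $\partial\Delta$. So for all but $O(m^{k-1}L^{1.1})$ of these grids, the $L^{1.1}$ steps along each run stay in $\Delta$. Each of their planes then has at least $L$ vertices in the set $S$ of facets of $P$ that cross $\Delta$. These grids therefore use $O(m)$ pieces and $O(m^{k-1})$ runs.

The arcs that contain fewer than $L^{1.1}$ members of one of these runs account for $O(m^{k-1}L^{1.1})$ more grids. All remaining grids are $L^{1.1}$-long, since $O(m)\le L^{1.21}$. Summing over the cells proves the claim.

Fix a large $L_0$. By Theorem~\ref{thm:grid} and Lemma~\ref{lem:ridge}, all but $o(n^k)$ facets are centers of $L_0$-long grids. Iterate the claim until $L^{1.2}>n$. The losses add up to $O(n^kL_0^{-0.1})$. The surviving grids use only planes with at least $n^{5/6}$ vertices, and hence at most $(1+o(1))n$ pieces.

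Join two pieces if they occur in a common grid. Their spaces $\cE$ are then orthogonal and meet only in $0$. Two orthogonal subspaces that are not positive definite share a null line. So in a clique of $k+1$ pieces, $k$ of the spaces would be positive definite. Their sum has a $1$-dimensional orthogonal complement, which cannot contain the last space. Hence there is no such clique, and there are at most $(1+o(1))(n/k)^k$ cliques of size $k$. Each surviving center is determined by its clique. Letting $L_0\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scribed}]
The upper bounds follow from Theorem~\ref{thm:grid} and Propositions~\ref{prop:low} and~\ref{prop:ridge}. For the lower bounds, take the product of $k$ regular polygons with unit edges, centered at the origin, with $\lfloor n/k\rfloor$ or $\lceil n/k\rceil$ edges each and $n$ edges in total. Its vertices lie on one sphere, and its edges touch another at their midpoints. So its polar is both $(d-1)$-scribable and $(d-2)$-scribable. The polar has $n$ vertices and $(1-o(1))(n/k)^k$ facets.
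\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
The first statement is Proposition~\ref{prop:facets}. The edges of $Q$ in a $3$-dimensional flat are edges of a polytope of dimension at most $3$, so they form a planar graph. By Proposition~\ref{prop:facets} and Lemma~\ref{lem:ridge}, a $(d-1)$-scribed or $(d-2)$-scribed polytope with a complete graph has no $2$-grid. For smaller $j$, use Proposition~\ref{prop:low}. In all cases Theorem~\ref{thm:grid} gives $o(n^k)$ facets.
\end{proof}

\section{Open problems}\label{sec:open}

The main question left open is the constant for circumscribed polytopes.

\begin{conjecture}
$\varphi_{d-1}(n)=(1+o(1))(n/k)^k$.
\end{conjecture}

Our proof of Proposition~\ref{prop:ridge} uses that two planes share at most two vertices. It breaks down here because two $3$-dimensional flats can share many.

Our error terms come from the regularity lemma and are far from the known constructions. For $d=4$, the examples of~\cite{NSW} show that the error in Theorem~\ref{thm:erickson} can be of order $n^{3/2}$.

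\begin{question}
Does every $4$-polytope with $n$ vertices have $O(n^{3/2})$ non-simplicial facets? Is there at least a bound $O(n^{2-c})$ with $c>0$?
\end{question}

In dimension $2k+1$, a hyperplane can meet $\Omega(n^k)$ faces of a simple polytope, and our method gives nothing. The conjecture of Chen and Padrol is not settled here in that case.

\begin{question}
For odd $d\ge5$, are there circumscribable neighborly $d$-polytopes with arbitrarily many vertices?
\end{question}

\end{document}
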